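\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\tr}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Inf}{\operatorname{Inf}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\title{The M\'ezard--Parisi formula with a polynomial error,\\
uniformly in the temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
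\begin{document}
\maketitle

\begin{abstract}
We show that the free energy of random $K$-sat and of the diluted even
$p$-spin models on $N$ spins is within $C(1+\beta)N^{-c}$ of the
M\'ezard--Parisi value. The exponent $c>0$ is absolute, and $C$ does not
depend on the inverse temperature $\beta$. The same rate follows for ground
states, including MAX-$K$-SAT and the maximum cut and independence number of
sparse Erd\H os--R\'enyi graphs. The lower bound holds for arbitrary Ising
clauses with a finite second moment. The proof describes each site by a noisy
channel and shows that these channels have polynomial metric entropy at all
temperatures.
\end{abstract}

\tableofcontents

\section{Introduction}

M\'ezard and Parisi \cite{MP} predicted that the free energy of a diluted spin
glass is the infimum of a functional of hierarchical spin distributions. Franz
and Leone \cite{FL} proved the upper bound for $K$-sat and $K$-spin models
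with even $K$; see also \cite{PT,Tal}. The lower bound was proved in 2026 by
Panchenko \cite{Pan} and by OpenAI \cite{OAI}. These theorems concern the limit
$N\to\infty$ at a fixed temperature. The argument of \cite{Pan} works with
subsequential limits of Gibbs measures, and gives no estimate of the error at
a given $N$.

This paper supplies such an estimate. The error is a fixed negative power of
$N$ times the size of the interaction, and the temperature enters in no other
way. The estimate therefore survives the limit $\beta\to\infty$. For example,
the expected maximum cut and independence number of $G(N,a/N)$ have the form
$\gamma N+O(N^{1-c})$, with $\gamma$ given by the M\'ezard--Parisi formula at
zero temperature. The existence of these two limits is due to Bayati, Gamarnik
and Tetali \cite{BGT}.

Uniformity in the temperature is the main difficulty. One new clause reweights
the Gibbs measure by a factor of order $e^\beta$. An argument that samples
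replicas, or expands in multioverlaps, pays this factor and leaves at best a
logarithmic rate for the ground state. We instead force the spins of a new
clause to take prescribed values, and treat the response of the system as the
output of a channel whose input is those values. The measure reweighted by
\emph{any} clause is dominated by the sum of the output laws. This domination
replaces all factors $e^\beta$. Section \ref{sec:outline} describes the
strategy. We use neither the Ghirlanda--Guerra identities nor ultrametricity.

Our exponent is very small, and the optimal one remains open. For the $K$-spin
model with odd $K$ we obtain only the lower bound.

\paragraph{Some related work.}
The lower bound of \cite{Pan}, which builds on \cite{rRSB}, was extended to
finite alphabets in \cite{Potts}. The M\'ezard--Parisi ansatz is derived from
the Franz--De Sanctis identities in \cite{FDS}. For Gaussian models,
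finite-size estimates were obtained by Aronow and Lopatto \cite{AL} and by
Camilli, Contucci and Mingione \cite{CCM}, among others.

Several of our tools are borrowed. The cavity scheme is that of Aizenman, Sims
and Starr \cite{ASS}. Summing different variables with different exponents is
the multiscale construction studied by Contucci and Mingione \cite{CM}, and
perturbing a model by copies of its own interactions goes back to stochastic
stability \cite{AC}. The pinning argument of Section \ref{sec:U} is from
\cite{Mon,RT,CKPZ}. The entropy bound of Section \ref{sec:cover} adapts the
layer-by-layer estimates for neural networks of \cite{BM} and uses a theorem
of \cite{ABCH}.

\section{Models and main result}

\subsection{The diluted models}

Fix $K\ge2$ and $\lambda>0$. Let $\theta$ be a random function on
$\{\pm1\}^K$ with a permutation-invariant law, and let $h$ be an independent
real random variable. Using independent copies of both, a Poisson variable
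$\pi(\lambda N)$ of mean $\lambda N$, and independent uniform indices, put
\[
 H_N(\sigma)=\sum_{a\le\pi(\lambda N)}
 \theta_a(\sigma_{i_{a,1}},\dots,\sigma_{i_{a,K}})+\sum_{i\le N}h_i\sigma_i,
 \qquad \sigma\in\{\pm1\}^N,
\]
\[
 F_N=\frac1N\E\log\sum_\sigma e^{H_N(\sigma)},\qquad
 E_N=\frac1N\E\max_\sigma H_N(\sigma).
\]
We write $J=\max|\theta|+|h|$ and $\|J\|=(\E J^2)^{1/2}$. The main examples are
\begin{align}
 \theta&=\beta g\,\sigma_1\cdots\sigma_K,\quad h=0
   &&\text{($K$-spin, $K$ even)},\label{ex1}\\
 \theta&=-\beta\textstyle\prod_{j\le K}\frac{1+g_j\sigma_j}2,\quad h=0
   &&\text{($K$-sat)},\label{ex2}\\
 \theta&=\beta(1-\sigma_1\sigma_2)/2,\quad h=0&&\text{(cuts)},\label{ex3}\\
 \theta&=-\beta(1+\sigma_1)(1+\sigma_2)/4,\quad h=\beta/2
   &&\text{(independent sets)}.\label{ex4}
\end{align}
Here $g$ is standard Gaussian or a symmetric sign, and the $g_j$ are
independent symmetric signs.

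\subsection{The M\'ezard--Parisi formula}

A \emph{trial} $\tr$ consists of exponents $0<\zeta_1<\dots<\zeta_r<1$ and the
law of a random vector $(Z_0,\dots,Z_r,\sigma)$ with $\sigma\in\{\pm1\}$. Given
a function $\varphi$ of $d$ spins, take $d$ independent copies of this vector.
Let $\E_j$ denote expectation given all copies of $Z_0,\dots,Z_j$, and set
\begin{equation}\label{eq:trial}
 Y_r=\log\E_re^{\varphi(\sigma_1,\dots,\sigma_d)},\qquad
 Y_{j-1}=\zeta_j^{-1}\log\E_{j-1}e^{\zeta_jY_j},\qquad
 \cV_\tr(\varphi)=\E Y_0.
\end{equation}
With $N_1\sim\mathrm{Pois}(\lambda K)$, define a random function of $(K-1)N_1$
spins by
\begin{equation}\label{eq:star}
 \varphi_{\rm cav}=\log\sum_{\varsigma=\pm1}\exp\Bigl(h\varsigma+
 \sum_{a\le N_1}\theta_a(\sigma_{a,1},\dots,\sigma_{a,K-1},\varsigma)\Bigr).
\end{equation}
The M\'ezard--Parisi functional and its infimum are
\begin{equation}\label{eq:P}
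 \cP(\tr)=\E\cV_\tr(\varphi_{\rm cav})-\lambda(K-1)\E\cV_\tr(\theta),
 \qquad \cP_*=\inf_\tr\cP(\tr).
\end{equation}
The recursion \eqref{eq:trial} computes averages over a Ruelle cascade
\cite[Theorem 2.9]{SKbook}, and it is additive over functions of disjoint sets
of spins. Thus \eqref{eq:P} is the functional of \cite{Pan} with magnetizations
$\E_r\sigma$ and a root coordinate $Z_0$. As noted there, the root coordinate
does not affect the infimum: it can be given its own exponent, which is then
sent to zero.

\begin{theorem}\label{thm:main}
There are an absolute constant $c>0$ and a constant $C=C(K,\lambda)$ such that,
for every law of $(\theta,h)$ with $\|J\|<\infty$ and every $N\ge1$,
\begin{equation}\label{eq:main}
 F_N\ge\cP_*-C(1+\|J\|)N^{-c}.
\end{equation}
In the models \eqref{ex1}--\eqref{ex4}, for all $\beta>0$ and $N\ge1$,
\begin{equation}\label{eq:two}
 0\le\cP_*-F_N\le C(1+\beta)N^{-c}.
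\end{equation}
\end{theorem}

\paragraph{The Franz--Leone upper bound.}
The first inequality in \eqref{eq:two} is known. It holds at every $N$ for the
models above with even $K$ by \cite{FL,PT}, and for $K$-sat with any $K$ by
Talagrand's extension \cite{Tal}; see \cite[Section 2]{Pan}. Our task is
\eqref{eq:main}.

\paragraph{Zero temperature.}
In a \emph{ground-state trial}, the exponents are arbitrary increasing positive
numbers and $\sigma$ is a function of $Z_0,\dots,Z_r$. Let $\cP_\infty$ be the
infimum of \eqref{eq:P} over these trials, with $\log\sum_\varsigma\exp$ in
\eqref{eq:star} replaced by $\max_\varsigma$.

\begin{corollary}\label{cor:zero}
For every law with $\|J\|<\infty$, we have $E_N\ge\cP_\infty-C\|J\|N^{-c}$. In
the models \eqref{ex1}--\eqref{ex4} with $\beta=1$,
\[
 0\le\cP_\infty-E_N\le CN^{-c}.
\]
\end{corollary}

For $K=2$ and $\lambda=a/2$, the clauses can be coupled with the edges of
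$G(N,a/N)$ so that they differ in $O(1)$ edges on average. Then $\max H_N$ is
the maximum cut in \eqref{ex3}, and $\max H_N+N/2$ is the independence number
in \eqref{ex4}. This gives the statement in the introduction.

\section{The perturbation and the structural theorem}\label{sec:pert}

Let $w$ be a large integer, let $2^d\le w$, and put $S=\{\pm1\}^d$ and $B=w^2$.
Let $\varpi$ be a law on functions $\varphi:S\to[-w,w]$ that gives mass at
least $1/3$ to the zero function. We perturb a Hamiltonian $H$ on $\{\pm1\}^n$
in two ways. To \emph{pin} a site means to fix its spin in the partition
function. All random choices below are independent.

\paragraph{Hidden variables.}
A set $A$ of sites, the \emph{pool}, carries variables
$\xi=((s_k)_{k\in A},\xi_1,\dots,\xi_M)$. The $s_k$ are uniform signs. Each
\emph{slot} $\xi_a$ is empty with probability $1/2$. Otherwise it is a pair
$(\varphi,I)$, where $\varphi\sim\varpi$ and $I$ is a uniform $d$-tuple of
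distinct sites of $A$. An occupied slot adds $\varphi(\sigma_I)$ to $H$. Every
site $k\in A$ that lies in no occupied slot is pinned to $s_k$.

\paragraph{Probes.}
A \emph{switch} on a block $I$ of $d$ sites is a random pair of alternatives,
numbered $0$ and $1$. With probability $1/2$ it is a \emph{flip}, whose
alternatives pin the first site of $I$ to $-1$ and to $+1$. Otherwise it is a
\emph{clause switch} $(s,\varphi)$, with $s$ uniform on $S$ and
$\varphi\sim\varpi$. Its alternative $0$ pins $\sigma_I$ to $s$, and its
alternative $1$ adds $\varphi(\sigma_I)$ to $H$.

Take $L$ disjoint blocks outside the pool. Block $\ell$ receives a switch, a
uniform \emph{time} $u_\ell\in(0,1)$ and a uniform \emph{threshold}
$g_\ell\in[-B,B]$; together these form a \emph{probe}. For $\omega\in\{0,1\}^L$,
let $X_1(\omega)$ be $\sum_\ell g_\ell\omega_\ell$ plus the logarithm of the
partition function with alternative $\omega_\ell$ in block $\ell$. Extend it to
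a right-continuous \emph{value process} $(X_t)_{0\le t\le1}$ that is constant
between probe times and satisfies
\begin{equation}\label{eq:X}
 X_{u-}=\frac1u\log\Bigl(\frac12\sum_{\omega_\ell=0,1}e^{uX_u}\Bigr)
 \qquad\text{at }u=u_\ell.
\end{equation}
Thus $X_t$ depends only on the bits with $u_\ell\le t$. The recursion is
monotone and commutes with adding constants. The number $X_0$ is our perturbed
log-partition function.

\begin{theorem}[Approximation by trials]\label{thm:struct}
There is an absolute constant $C_0$, and there are integers $M,m,L\le w^{C_0}$
depending only on $w$ and $d$, with the following property. Let
$n\ge m+(L+1)d$. Let $H$ be random, with a law invariant under permutations of
the sites, and suppose that flipping one spin changes $H$ by at most $w$.
Perturb $H$ with a pool of $m-d$ sites, $M$ slots and $L$ probes. Let $I$ be a
$d$-tuple of distinct sites not used by the perturbation, and let $X^\varphi$
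be the value process after adding $\varphi(\sigma_I)$. Then there is a random
trial $\tr$, not depending on $\varphi$, such that
\[
 \int\bigl|\E(X_0^\varphi-X_0^0)-\E\cV_\tr(\varphi)\bigr|\,\varpi(d\varphi)
 \le C_0/w.
\]
\end{theorem}

The interactions may be as large as $w$, and yet the size of the perturbation
is polynomial in $w$. This is the source of the uniformity in temperature.
Until Section \ref{sec:final}, the letters $C$ and $c$ denote positive absolute
constants.

\section{Outline of the proof}\label{sec:outline}

The recursion \eqref{eq:X} defines a law for the bits $\omega$. Pinning $I$ to
different values $s$ changes this law, so we obtain a channel $s\mapsto\omega$.
The effect of any function $\varphi(\sigma_I)$ is a functional of this channel.
If the channel is a product of one-site channels, the functional is the value
of a trial (Section \ref{sec:chan}). We must therefore factorize the channel
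without changing the functional.

We include $I$ in the pool and adopt the view of an observer who sees $\omega$
but not $\xi$. For this observer the sites of the pool play symmetric roles, so
the pinning argument applies. It produces a function $U(\omega)$ such that,
given $U$, the channel factorizes. The entropy of $U$ is polynomial in $w$
because one-site channels have polynomial metric entropy (Section
\ref{sec:cover}).

It remains to see that hiding $\xi$ and revealing $U$ are both harmless. The
probes take care of $\xi$. A typical one among $L$ probes says almost nothing
about $\xi$, and this forces the likelihood ratio of a switch to be almost
independent of $\xi$ (Section \ref{sec:switch}). The slots take care of $U$,
since a typical one among $M$ slots has almost no influence on its law (Section
\ref{sec:U}). Section \ref{sec:complete} combines these facts, and Section
\ref{sec:final} carries out the cavity computation.

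\section{Channels}\label{sec:chan}

Fix $0<\zeta_1\le\dots\le\zeta_r\le\zeta_{r+1}=1$, and put
$\alpha_j=\zeta_j/\zeta_{j+1}$. A \emph{channel} with a finite input set $S$ is
a family $P=(P^s)_{s\in S}$ of probability measures on sequences
$y=(y_1,\dots,y_r)$, with a common finite support. Write $P^s_j$ for the
probability of $(y_1,\dots,y_j)$. For $x\in\mathbb R^S$, define
\begin{equation}\label{eq:V}
 x_j(s)=x(s)+\sum_{k\le j}\frac1{\zeta_k}\log\frac{P^s_k}{P^s_{k-1}},\qquad
 e^{Y_r}=\sum_se^{x_r(s)},\qquad
 e^{\zeta_jY_{j-1}}=\sum_{y_j}e^{\zeta_jY_j},
\end{equation}
and $V(x,P)=Y_0$. Merging consecutive levels with equal exponents, or deleting
final levels with exponent one, does not change $V$. Let $Q^*$ be the law of
$(s,y)$ with
\[
 Q^*(y_j\mid y_1,\dots,y_{j-1})=e^{\zeta_j(Y_j-Y_{j-1})},\qquad
 Q^*(s\mid y)=e^{x_r(s)-Y_r}.
\]
We write $\Ent$ for entropy and $\Inf$ for mutual information.

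\begin{lemma}\label{lem:var}
(a) With $Q_j$ denoting the probability of $(y_1,\dots,y_j)$ under $Q$,
\begin{equation}\label{eq:var}
 V(x,P)=\max_Q\E_Q\Bigl[x(s)+\sum_{j\le r}
 \Bigl(\frac1{\zeta_j}-\frac1{\zeta_{j+1}}\Bigr)\log\frac{P^s_j}{Q_j}
 +\log\frac{P^s(y)}{Q(s,y)}\Bigr].
\end{equation}
The maximum is attained at $Q^*$, and $Q^*(s,y)\le P^s(y)$.

(b) Replacing the exponents by $(\zeta'_j)$ changes $V$ by at most
$2\log|S|\cdot\max_j|1/\zeta_j-1/\zeta'_j|$.
\end{lemma}
\begin{proof}
For $Q=Q^*$ the bracket telescopes to the constant $Y_0$. For another $Q$, the
difference between $Y_0$ and the expectation is thus a nonnegative combination
of relative entropies. Backward induction gives $Y_j\ge x_j(s)$, and summation
by parts gives
\[
 \log\frac{Q^*(s,y)}{P^s(y)}=-\zeta_1(Y_0-x(s))
 -\sum_{j\le r}(\zeta_{j+1}-\zeta_j)(Y_j-x_j(s))\le0.
\]
For (b), the expectation in \eqref{eq:var} equals
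$\E_Qx+\Ent_Q(s\mid y)+\sum_j(i_j-k_j)/\zeta_j$. Here
$i_j=\Inf_Q(s;y_j\mid y_{<j})$, and $k_j$ is the mean relative entropy of
$Q(y_j\mid s,y_{<j})$ with respect to $P^s(y_j\mid y_{<j})$. We have
$\sum i_j\le\log|S|$. If $Q(s,y)\le P^s(y)$, then also
$\sum k_j\le\Ent_Q(s)\le\log|S|$. Apply this to both maximizers.
\end{proof}

It is useful to rewrite \eqref{eq:V} in terms of norms. Conditioning on
$y_1,\dots,y_j$ gives a channel \emph{at depth $j$}. For $p\in[0,\infty)^S$, put
$G_P(p)=\|p\|_1$ at depth $r$. For $P$ at depth $j-1$, with $y$ now denoting its
first output and $P_y$ the conditioned channel, put
\[
 G_P(p)=\sum_y\widetilde G_{P_y}\bigl((p_sP^s(y))_s\bigr),\qquad
 \widetilde G_{P_y}(p)=G_{P_y}(p^{1/\alpha_j})^{\alpha_j}.
\]
Then $V(x,P)=\zeta_1^{-1}\log G_P(e^{\zeta_1x})$.

\begin{lemma}\label{lem:norm}
Each $G_P$ and $\widetilde G_P$ is homogeneous, monotone and subadditive, and
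equals one on the coordinate vectors. In particular, it lies between
$\max_sp_s$ and $\|p\|_1$ and is $1$-Lipschitz for $\|\cdot\|_1$. If
$|G_P(p)-G_{P'}(p)|\le\sum_se_sp_s$ for all $p$, with $e_s\ge0$, then the same
holds for $\widetilde G$. At depth zero it implies
$|V(x,P)-V(x,P')|\le\zeta_1^{-1}\sum_se_s$.
\end{lemma}
\begin{proof}
The first properties pass from $G$ to $\widetilde G$ by convexity of
$t^{1/\alpha}$, and then to the sum over $y$. Since $G_P(p^{1/\alpha})$ and
$G_{P'}(p^{1/\alpha})$ are at least $(\max p)^{1/\alpha}$, the mean value
theorem gives
\[
 |\widetilde G_P(p)-\widetilde G_{P'}(p)|
 \le(\max p)^{1-1/\alpha}\sum_se_sp_s^{1/\alpha}\le\sum_se_sp_s.
\]
The last claim follows from $G\ge\max p$.
\end{proof}

The product $\otimes_k\tau_k$ of channels has separate inputs and independent
outputs. A random pair $(x,\tau)$, where $\tau$ is a channel with input set
$\{\pm1\}$, defines a trial when the exponents are distinct and less than one:
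take $Z_0=(x,\tau)$, and let $(\sigma,Z_1,\dots,Z_r)$ have the law $Q^*$. For
independent copies $(x_k,\tau_k)$ and $x(s)=\sum_kx_k(s_k)$,
\begin{equation}\label{eq:totrial}
 \cV_\tr(\varphi)=\E\bigl[V(x+\varphi,\otimes_k\tau_k)-V(x,\otimes_k\tau_k)\bigr].
\end{equation}
Indeed, the law $Q^*$ of the second term is the product of the one-site laws,
and the difference of the two recursions \eqref{eq:V} satisfies
\eqref{eq:trial}.

\section{The metric entropy of one-site channels}\label{sec:cover}

Suppose that $W\ge2$, $r\le W$, $\zeta_1\ge1/W$ and
$1/2\le\alpha_j\le1-1/W$. A channel with input set $\{\pm1\}$ is
\emph{admissible} if the log-likelihood ratio of each output, given the earlier
ones, is at most $W$ in absolute value.

\begin{proposition}\label{prop:cover}
For $0<\eta<1/2$, the admissible channels at any depth can be divided into at
most $\exp((W/\eta)^C)$ classes so that
\[
 |G_{\tau\otimes P}(p)-G_{\tau'\otimes P}(p)|\le\eta\|p\|_1
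\]
for all $\tau,\tau'$ in one class, all channels $P$ at that depth, and all $p$.
\end{proposition}

We use the following result \cite[Lemma 3.5]{ABCH}. Consider a class of
$[0,1]$-valued functions on a finite set $\mathcal X$. Points $q_1,\dots,q_k$
are \emph{shattered with margin $\gamma$} if there are numbers $c_i$ such that,
for every choice of signs $\epsilon_i$, some function $f$ of the class
satisfies $\epsilon_i(f(q_i)-c_i)\ge\gamma$ for all $i$. If no more than $k$
points can be shattered with margin $\eta/4$, then the class is covered by
$\exp(C(k+1)\log^2(2|\mathcal X|/\eta))$ sets of diameter $2\eta$ in the
supremum norm.

\begin{proof}
\emph{1. Reduction to a common input.}
By continuity we may assume $p>0$. For each input $\sigma$ of $\tau$, run
\eqref{eq:V} for $P$ with initial weights $p(\sigma,\cdot)$, and let
$\nu^\sigma$ be the law of $y$ under the resulting $Q^*$. The terminal value of
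this recursion is its initial value plus
$\sum_k\zeta_k^{-1}\log(\nu^\sigma_k/\nu^\sigma_{k-1})$. Since \eqref{eq:V} is
determined by its terminal values,
\[
 G_{\tau\otimes P}(p)=G_{\tau\odot\nu}(p'),\qquad
 p'_\sigma=G_P(p(\sigma,\cdot)),
\]
where $\tau\odot\nu$ is the channel $\sigma\mapsto\tau^\sigma\otimes\nu^\sigma$.
Note that $\|p'\|_1\le\|p\|_1$. For a channel $P$ with input set $\{\pm1\}$, put
\[
 \rho_P(u)=2\cosh(u/2)-G_P(e^{u/2},e^{-u/2})\in[0,1].
\]
Then $G_P(p)=\|p\|_1-\sqrt{p_+p_-}\,\rho_P(\log(p_+/p_-))$. It suffices to
approximate $\rho_{\tau\odot\nu}(u)$ uniformly in $\nu$ and $u$.

\emph{2. A subcritical branching recursion.}
At depth $r$ we have $\rho=0$. Let $P$ be at depth $j-1$, and write
$\alpha=\alpha_j$ and $u_y=u+\log(P^+(y)/P^-(y))$. By homogeneity,
\[
 \rho_P(u)=\sum_y\sqrt{P^+(y)P^-(y)}\,
 \Bigl[2\cosh\frac{u_y}2-\Bigl(2\cosh\frac{u_y}{2\alpha}
 -\rho_{P_y}(u_y/\alpha)\Bigr)^\alpha\Bigr].
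\]
Define $\pi_n\ge0$ by $\sum_n\pi_nz^n=2-(2-z)^\alpha$. This is a probability
distribution with mean $\alpha\le1$. Expanding the power gives
\begin{equation}\label{eq:branch}
 \rho_P(u)=\sum_y\sqrt{P^+(y)P^-(y)}\sum_{n\ge0}\pi_n\,\gamma_n(u_y)\,
 \rho_{P_y}(u_y/\alpha)^n,
\end{equation}
where $\gamma_n(u)=\cosh(u/2\alpha)^{\alpha-n}$ for $n\ge1$, and
\[
 \gamma_0(u)=f(u/2)/f(0),\qquad f(v)=2\cosh v-(2\cosh(v/\alpha))^\alpha\ge0.
\]
For $n\ge1$, the function $\gamma_n$ takes values in $[0,1]$ and is
$n$-Lipschitz. For $v\ge0$ and $z=e^{-2v/\alpha}$,
\[
 f'(v)=e^v\bigl[1-z\cdot z^{\alpha-1}-(1-z)(1+z)^{\alpha-1}\bigr].
\]
Jensen's inequality for $t^{\alpha-1}$ shows that $f'(v)\le0$, because
$z\cdot z+(1-z)(1+z)=1$. Also $f'(v)\ge-e^vz^\alpha\ge-1$, and
$f(0)=2-2^\alpha\ge1/W$. So $\gamma_0$ takes values in $[0,1]$ and is
$W$-Lipschitz.

\emph{3. Queries.}
A \emph{query} $q$ is a finite rooted tree, with generations on consecutive
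levels and no vertex beyond level $r$, that has a function
$\gamma:\mathbb R\to[0,1]$ at each vertex. Let $|q|$ be its number of vertices.
If the root is on level $j$, has the function $\gamma_q$ and has subtrees $q'$,
define for $\tau$ at depth $j-1$
\begin{equation}\label{eq:query}
 \Phi_q(\tau,u)=\sum_y\sqrt{\tau^+(y)\tau^-(y)}\;\gamma_q(u_y)
 \prod_{q'}\Phi_{q'}(\tau_y,u_y/\alpha_j),
\end{equation}
with $u_y$ computed from $\tau$.

For $P=\tau\odot\nu$, the weights $\sqrt{P^+P^-}$ factorize and the
log-likelihood ratios add. Iterate \eqref{eq:branch}, sampling the outputs of
$\nu$ from the subprobability weights $\sqrt{\nu^+\nu^-}$ and the numbers of
children from $\pi$. This writes $\rho_{\tau\odot\nu}(u)$ as the integral of
$\Phi_q(\tau,0)$ against a subprobability measure on queries that does not
depend on $\tau$. Its functions are translates of the $\gamma_n$, and the
integral of $|q|$ is at most $r$.

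Discard queries with $|q|>n_0:=W/\eta$, at a cost $\eta$. The remaining
functions are $n_0$-Lipschitz. For admissible $\tau$ they are evaluated only on
$[-W^3,W^3]$. Replace them by members of a fixed $(\eta/n_0)$-net of the
$n_0$-Lipschitz functions from this interval to $[0,1]$, at a further cost
$\eta$. We are left with a finite set $\mathcal X$ of queries, and
$\log|\mathcal X|\le(W/\eta)^C$.

\emph{4. A Gaussian bound.}
Suppose that $k$ queries of $\mathcal X$ are shattered with margin $\eta/4$ by
the functions $q\mapsto\Phi_q(\tau,0)$. Fix $2^k$ channels that shatter them.
For a list $\mathbf q$ of queries rooted on one level, and independent standard
Gaussian variables $g_q$, let
\[
 \Gamma(\mathbf q)=\E\max_{(\tau,u)}\sum_{q\in\mathbf q}|q|^{-1/2}g_q\Phi_q(\tau,u).
\]
The maximum is over the pairs reached from the fixed channels in
\eqref{eq:query}, and over one extra index at which all functions are zero.

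The weights in \eqref{eq:query} have mass at most one and do not depend on $q$.
So $\Gamma$ can only increase if we replace the sum over $y$ by a single term
and maximize over $y$ as well. For two such terms, the Cauchy--Schwarz
inequality and $|q|=1+\sum|q'|$ give
\[
 \frac1{|q|}\Bigl|\gamma_q\prod\Phi_{q'}-\bar\gamma_q\prod\bar\Phi_{q'}\Bigr|^2
 \le|\gamma_q-\bar\gamma_q|^2+\sum_{q'}\frac{|\Phi_{q'}-\bar\Phi_{q'}|^2}{|q'|}.
\]
Let $\mathbf q'$ list all the subtrees $q'$. The Sudakov--Fernique inequality
yields
\[
 \Gamma(\mathbf q)\le\Gamma(\mathbf q')+
 \E\sup_{|u|\le W^3}\Bigl|\sum_{q\in\mathbf q}g_q\gamma_q(u)\Bigr|.
\]
Every list that occurs has at most $kn_0$ entries. Bounding the supremum by the
value at zero plus the integral of the absolute derivative, we see that the
last term is at most $(1+2W^3n_0)\sqrt{kn_0}$. Hence the original list has
$\Gamma\le W(1+2W^3n_0)\sqrt{kn_0}$. Shattering gives
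$\Gamma\ge c\eta k/\sqrt{n_0}$. Therefore $k\le(W/\eta)^C$.

The result of \cite{ABCH} now gives $\exp((W/\eta)^C)$ classes, within each of
which $\rho_{\tau\odot\nu}(u)$ varies by at most $5\eta$. Replace $\eta$ by
$\eta/5$.
\end{proof}

\section{The likelihood ratio of a switch}\label{sec:switch}

Let $H$ be as in Theorem \ref{thm:struct}. Perturb it with a pool of at most
$m$ sites, $M\le m$ slots and $L$ probes. On one further block $I$, place an
independent switch. We regard $H$, the probes and this switch as known. They
are fixed in all conditional expectations and are averaged last.

For $b=0,1$, let $X^b$ be the value process with alternative $b$ on $I$. Define
a law $\PP^b$ of $(\xi,\omega,\sigma)$ as follows. First sample $\xi$. Then
sample the bits in the order of their times, with probabilities
$\frac12\exp u_\ell(X^b_{u_\ell}-X^b_{u_\ell-})$. Finally sample $\sigma$ from
the Gibbs measure. Put
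\[
 \cF_t=\sigma(\omega_\ell:u_\ell\le t),\quad \cR_t=\cF_t\vee\sigma(\xi),\quad
 D_t=X^1_t-X^0_t,\quad \Xi_t=\int_0^tD_u\,du.
\]
Pinning a site costs at most $w+1$, so $|D_t|\le B-1$. Summation by parts gives
\begin{equation}\label{eq:LR}
 \Lambda_t:=\log\frac{d\PP^1}{d\PP^0}\Big|_{\cR_t}
 =\sum_{u_\ell\le t}u_\ell(D_{u_\ell}-D_{u_\ell-})=tD_t-\Xi_t.
\end{equation}
This formula applies to any two systems with the same probes. For a clause
switch $(s,\varphi)$ we have $D_t\ge\varphi(s)$ and
$\PP^1(\sigma_I=s\mid\cR_1)=e^{\varphi(s)-D_1}$. Hence
\begin{equation}\label{eq:LRend}
 R_*:=\frac{d\PP^1(\,\cdot\,\cap\{\sigma_I=s\})}{d\PP^0}\Big|_{\cR_1}
 =e^{\varphi(s)-\Xi_1}\le1.
\end{equation}
In this case, let $\cF_*$ and $\cR_*$ be obtained by adjoining $\sigma_I$ to
$\cF_1$ and $\cR_1$.

In this section $b$ is uniform and $\PP$ is the resulting mixture. Write
$\Pi(\cA)=\PP(b=1\mid\cA)$. Thus $\Pi(\cR_t)=\psi(\Lambda_t)$, where
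$\psi(x)=1/(1+e^{-x})$.

\begin{proposition}\label{prop:switch}
Let $0<\delta<1$ and $L\ge m(w/\delta)^C$. There are $\cF_t$-measurable
variables $\widehat D_t\in[-B,B]$ such that
\[
 \int_0^1\E|\Pi(\cR_t)-\Pi(\cF_t)|\,dt\le\delta,\qquad
 \int_0^{1/B}\E|D_t-\widehat D_t|\,dt\le\delta.
\]
For a clause switch, also $\E|\Pi(\cR_*)-\Pi(\cF_*)|\le\delta$.
\end{proposition}

\begin{proof}
Put $\eps=c\delta^2\le1/100$ with $c$ small. Below, $\Upsilon$ denotes various
absolute powers of $B/\eps$.

\emph{1. One more probe.}
Turn the switch on $I$ into an additional probe with time $t$ and threshold
$g$. Let $\PP^{t,g}$ be the resulting law on $\cR_t$, which does not include the
new bit. Given $\cR_t$, that bit equals one with probability
$p_{t,g}=\psi(t(D_t+g))$. Define
\[
 f_{t,g}=\E^{t,g}[p_{t,g}\mid\c F_t],\qquad
 e(t)=\int_{-B}^B\E^{t,g}|p_{t,g}-f_{t,g}|\,dg.
\]
Changing $\xi$ changes the value process by at most $6mw$. By \eqref{eq:LR},
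the $L+1$ bits carry at most $12mw$ information about $\xi$. The $L+1$ probes
are exchangeable once $H$ is averaged. So, by the chain rule, the new bit
carries on average at most $12mw/L$, given the earlier bits. Pinsker's
inequality gives $\E\int_0^1e(t)\,dt\le CB\sqrt{mw/L}$. By the choice of $L$ we
may assume, for each $\Upsilon$ below, that
\begin{equation}\label{eq:small}
 \Upsilon\,\E\int_0^1e(t)\,dt\le\eps^5.
\end{equation}

\emph{2. The probe reaches the undecided paths.}
Put
\[
 \Theta_t^\pm=\int_{1/B}^t\log\bigl(1+e^{\pm u(D_u-D_t)}\bigr)\frac{du}u,
\]
which is understood to be zero for $t\le1/B$. We claim that, for
$t\le t'\le t+1/B$ and on $\cR_{t'}$,
\begin{equation}\label{eq:dens}
 \frac{d\PP^{t',g}}{d\PP^0}\ge c\,e^{-\Theta^+_t-t(g+D_t)^+},\qquad
 \frac{d\PP^{t',g}}{d\PP^1}\ge c\,e^{-\Theta^-_t-t(g+D_t)^-}.
\end{equation}
For $u<t'$, let $E_u$ be the value process with the new probe minus $X^0_u$.
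Then $t'E_{t'-}\ge-\log2$ and $E_u\le2B$. Moreover,
\[
 E_u\le u^{-1}\log\bigl(1+e^{u(D_u+g)}\bigr).
\]
Indeed, this holds just before $t'$. It is preserved by \eqref{eq:X}, which is
linear in $e^{uX}$, and its right side increases as $u$ decreases between probe
times. The logarithm of the first density is $t'E_{t'-}-\int_0^{t'}E_u\,du$. Use
the bound $2B$ on $[0,1/B]\cup[t,t']$ and the last display elsewhere. This
proves the first inequality in \eqref{eq:dens}. The second is symmetric.

Next we show that
\begin{equation}\label{eq:theta}
 \E^1e^{\Theta_t^+/2}\le2B,\qquad \E^0e^{\Theta_t^-/2}\le2B.
\end{equation}
Let $\Delta_v$ be the jump of $D$ at a probe time $v$. By \eqref{eq:LR} and
Jensen's inequality, $\E^1[e^{-a\Delta_v}\mid\cR_{v-}]\le1$ for $0\le a\le v$.
For $\kappa\in[1,2)$, let $v_1,v_2,\dots$ be the points $2^{-k}\kappa$,
$k\in\mathbb Z$, that lie in $[1/B,t]$. There are at most $1+\log_2B$ of them.
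Expand
\[
 \prod_i\bigl(1+e^{v_i(D_{v_i}-D_t)/2}\bigr).
\]
Each term has the form $\exp(-\sum_va_v\Delta_v)$, with nonrandom coefficients
$0\le a_v\le\sum_{v_i<v}v_i/2\le v$. So the product has $\PP^1$-mean at most
$2B$. Since $1+e^y\le(1+e^{y/2})^2$, the variable $\Theta_t^+/2$ is at most the
average of the logarithm of this product over log-uniform $\kappa$. Jensen's
inequality gives the first bound in \eqref{eq:theta}. The second is symmetric.

Let $A_0=\log(1/\eps)$, and let $\cO_t$ be the event that $|\Lambda_t|\le A_0$
and $\Theta_t^\pm\le40\log(B/\eps)$. On $\{|\Lambda_t|\le A_0\}$ we have
$\PP\le\PP^b/\eps$ on $\cR_t$ for both $b$. Hence
\begin{equation}\label{eq:O}
 \PP(|\Lambda_t|\le A_0,\ \cO_t^c)\le(\eps/B)^{10}.
\end{equation}
By \eqref{eq:dens}, on the event $\cO_t$ we have
\begin{equation}\label{eq:dom}
 \PP\le\Upsilon\,\PP^{t',g}\text{ on }\cR_{t'}\qquad\text{if }t'=t,
 \text{ or if }t|g+D_t|\le A_0+1.
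\end{equation}
In the first case, use the bound in \eqref{eq:dens} selected by the sign of
$g+D_t$. In the second, use both.

\emph{3. Estimating $D$.}
The function $y\mapsto\int_{-B}^B\psi(t(y+g))\,dg$ has derivative at least
$t/3$ on $[1-B,B-1]$. Let $\widehat D_t$ be the point of this interval where it
is closest to $\int f_{t,g}\,dg$. Then
$|\widehat D_t-D_t|\le(3/t)\int|p_{t,g}-f_{t,g}|\,dg$. Apply \eqref{eq:O},
\eqref{eq:dom} and \eqref{eq:small}, with the trivial bound for
$t\le(\eps/B)^{10}$. We obtain
\begin{equation}\label{eq:Dhat}
 \int_0^1\E\bigl[|\widehat D_t-D_t|;\ |\Lambda_t|\le A_0\bigr]dt\le2\eps^5.
\end{equation}
Since $|\Lambda_t|\le2$ for $t\le1/B$, this proves the second assertion.

\emph{4. Estimating the posterior.}
Let $T$ be the first time at which $|\Lambda_t|>A_0$, and put
$\widehat\Xi_t=\int_0^t\widehat D_u\,du$. By \eqref{eq:Dhat}, with probability
at least $1-\eps$ we have $|\widehat\Xi_t-\Xi_t|\le\eps^2$ for all $t<T$. Take a
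grid in $(0,1)$ with spacing $\eps^2/B$ and a uniformly random offset.

At the first grid point, set $\widehat\Pi=1/2$. For consecutive grid points
$t<t'$, let $\widehat\Pi_{t'}$ be the average of $f_{t',g}$ over
$g\in-\widehat\Xi_t/t'+[0,\eps^2]$. If $t<T$ and
$|\widehat\Xi_t-\Xi_t|\le\eps^2$, then \eqref{eq:LR} shows that all these $g$
satisfy
\[
 |t'(D_{t'}+g)-\Lambda_{t'}|\le3\eps^2,\qquad t|g+D_t|\le A_0+1.
\]
So $p_{t',g}$ is within $\eps^2$ of $\Pi(\cR_{t'})$, and \eqref{eq:dom} applies
on $\cO_t$. For a clause switch, treat $*$ as one more grid point, following
the last point $t$. In view of \eqref{eq:LRend}, set
$\widehat\Pi_*=\psi(\varphi(s)-\widehat\Xi_t)$ if $\sigma_I=s$, and
$\widehat\Pi_*=1$ otherwise. Markov's inequality, \eqref{eq:small},
\eqref{eq:O} and a union bound over the grid now show that, with probability
$1-C\eps$,
\begin{equation}\label{eq:grid}
 |\widehat\Pi_{t'}-\Pi(\cR_{t'})|\le\eps\quad
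 \text{at every grid point $t'$ with no predecessor in $[T,1]$.}
\end{equation}

Fix a target grid point $t$. Let $\varrho$ be the first grid point with
$\widehat\Pi_\varrho\notin(2\sqrt\eps,1-2\sqrt\eps)$, or $\varrho=t$ if there is
no such point before $t$. Then $\widehat\Pi_\varrho$ is $\cF_t$-measurable. At
time $T$, the martingale $\Pi(\cR_\cdot)$ is within $\eps$ of $0$ or $1$. By
Doob's inequality, it then stays within $\sqrt\eps$ of that endpoint, except
with probability $\sqrt\eps$. When this happens and \eqref{eq:grid} holds,
$\varrho$ is no later than the first grid point in $[T,1]$, so
$|\widehat\Pi_\varrho-\Pi(\cR_\varrho)|\le\eps$. If moreover $\varrho<t$, then
$\Pi(\cR_\varrho)$ is within $3\sqrt\eps$ of $0$ or $1$. From such a value, the
martingale moves by at most $6\sqrt\eps$ in conditional mean. Therefore
\[
 \E|\Pi(\cR_t)-\Pi(\cF_t)|\le2\E|\Pi(\cR_t)-\widehat\Pi_\varrho|\le C\sqrt\eps
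\]
on average over the offset, which gives the two remaining assertions.
\end{proof}

\section{The side information}\label{sec:U}

\subsection{Parameters and conventions}

Let $\eta=w^{-C_1}$, where the absolute constant $C_1$ will be chosen last. Call
a nonnegative quantity \emph{negligible} if its mean is at most $Cw^C\eta^c$,
with $C$ and $c$ independent of $C_1$. The mean includes $H$, the probes, and,
where they occur, a uniform tuple $I$ and $\varphi\sim\varpi$. Negligibility is
preserved under sums of $w^C$ terms, multiplication by $w^C$, and square roots.
In particular, we may condition on the values of $d$ signs, or on $\varphi=0$.

We will use the times and exponents
\[
 t_j=\zeta_j=w^{-5}+(j+a_0)w^{-12},\qquad 0\le j\le r:=w^{12}-w^7-2,
\]
where $a_0\in(0,1)$. They satisfy the assumptions of Section \ref{sec:cover}
with $W=w^{12}$. Let $\Delta_0=(w/\eta)^C$ bound the logarithm of the number of
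classes in Proposition \ref{prop:cover} plus $\log(2/\eta)$. Set
\[
 l_0=\lceil d^2\Delta_0/\eta\rceil,\qquad \Delta=rl_0\Delta_0,\qquad
 M=\lceil\Delta/\eta\rceil,\qquad m=\lceil d^2M/\eta\rceil.
\]
Take $L$ from Proposition \ref{prop:switch} with $\delta=\eta$. All these
numbers are at most $(w/\eta)^C$.

From now on, $\PP$ denotes the law of $(\xi,\omega)$ for a pool $A$ of $m$
sites, with $M$ slots, $L$ probes and no further block. Let $I$ be a uniform
$d$-tuple of distinct sites of $A$. We write $\PP^s$ and $\PP^\varphi$ for the
two laws of Section \ref{sec:switch} with pool $A\setminus I$ and the clause
switch $(s,\varphi)$ on $I$. The corresponding value processes are $X^s$ and
$X^\varphi$. A slot under $\PP$ meets $I$ with probability at most $d^2/m$.
Consequently, for the slots, the signs outside $I$ and the bits,
\begin{equation}\label{eq:avoid}
 \PP^s\approx\PP(\,\cdot\mid s_I=s),\qquad
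 \PP^\varphi\approx\PP\text{ with one more slot }(\varphi,I),
\end{equation}
with errors at most $\eta$ in total variation. The same holds for a flip at one
site $k\in A$, with pool $A\setminus\{k\}$.

Statements about posteriors can be moved across \eqref{eq:avoid}. Indeed, for
two laws $\PP^0,\PP^1$ and $\sigma$-fields $\cA\subset\cA'$, the quantity
$\E|\Pi(\cA')-\Pi(\cA)|$ is within a factor of two of
\begin{equation}\label{eq:suff}
 \tfrac12\inf_f\bigl\|\PP^1-f\cdot(\PP^0+\PP^1)\bigr\|_{1,\cA'}.
\end{equation}
Here $f$ runs over the $\cA$-measurable functions with values in $[0,1]$, and
the norm is the $L^1$ norm of a measure on $\cA'$. This expression is Lipschitz
in the two laws.

By averaging over $a_0$, we can fix it so that, for the flips and clause
switches just described, the first integrand in Proposition \ref{prop:switch}
is negligible at every $t_j$, and the second is negligible at $t_0$. We say
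that a quantity is negligible \emph{at good times} if this holds at every $t_j$
and also after integration over $t\in(0,1)$.

\subsection{Construction of \texorpdfstring{$U$}{U}}

Fix $H$ and the probes. Let $y_j$ collect the bits with times in
$(t_{j-1},t_j]$. We define functions $U_r,\dots,U_1$ of $\omega$, in this order.
Suppose that $U_{j+1},\dots,U_r$ are defined, and put
$\cH_j=\cF_{t_j}\vee\sigma(U_{j+1},\dots,U_r)$. For $k\in A$, let $\tau_j(k)$ be
the channel at depth $j$ given by
\[
 \sigma\longmapsto\PP\bigl((y_{j+1},\dots,y_r)\in\cdot\mid\cH_j,\ s_k=\sigma\bigr).
\]
Changing $s_k$ changes the value process by at most $w$. By \eqref{eq:LR}, the
posterior log-odds of $s_k$ given any function of $\omega$ lie in $[-2w,2w]$.
So $\tau_j(k)$ is admissible. The \emph{label} $z_j(k)$ consists of the class
of $\tau_j(k)$ and of $\PP(s_k=1\mid\cH_j)$ rounded to a multiple of $\eta$. It
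takes at most $e^{\Delta_0}$ values.

Let $k_1,k_2,\dots$ be independent and uniform in $A$, and let
$\cA=\cF_{t_{j-1}}\vee\sigma(U_{j+1},\dots,U_r)$. The numbers
\[
 \mathsf h(l)=\Ent\bigl(z_j(k_{l+1})\bigm|\cA,\ (k_i)_{i\le l+1},\ (z_j(k_i))_{i\le l}\bigr)
\]
are nonincreasing and lie in $[0,\Delta_0]$. Given $\cA$, the indices and the
first $l$ labels, the mean relative entropy between the law of the next $d$
labels and the product of its marginals is at most
$d(\mathsf h(l)-\mathsf h(l+d))$. For some $l<l_0$ this is at most
$d^2\Delta_0/l_0\le\eta$. Fix such an $l$ and a choice of $k_1,\dots,k_l$ that
is at least as good as the average, and put $U_j=(z_j(k_i))_{i\le l}$.

Let $U=(U_1,\dots,U_r)$. It takes at most $e^\Delta$ values. Since $U_j$ is
$\cH_j$-measurable, we have $\cH_j=\cF_{t_j}\vee\sigma(U)$ for $0\le j\le r$.
In particular, conditioning $\tau_{j-1}(k)$ on $y_j$ gives $\tau_j(k)$. By
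Pinsker's inequality and $d^2/m\le\eta$,
\begin{equation}\label{eq:pin}
 \Bigl\|\PP\bigl((z_j(k))_{k\in I}\in\cdot\mid\cH_{j-1}\bigr)
 -\bigotimes_{k\in I}\PP\bigl(z_j(k)\in\cdot\mid\cH_{j-1}\bigr)\Bigr\|_1
 \quad\text{is negligible}.
\end{equation}

\subsection{\texorpdfstring{$U$}{U} does not change the posteriors}

\begin{lemma}\label{lem:post}
The relative entropy of $\PP(s_I\in\cdot\mid\cF_t,U,\xi_1,\dots,\xi_M)$ with
respect to $\bigotimes_{k\in I}\PP(s_k\in\cdot\mid\cF_t)$ is negligible at good
times.
\end{lemma}
\begin{proof}
Let $\iota_k$ be the information, given $\cF_t$, between $s_k$ and all the
other hidden variables. Binary entropy is H\"older continuous, so $\iota_k$ is
negligible at good times by Proposition \ref{prop:switch} for flips and
\eqref{eq:avoid}. Let $\cA=\cF_t\vee\sigma(U,\xi_1,\dots,\xi_M)$. The chain rule
gives
\[
 \Ent(s_A\mid\cA)\ge\sum_{k\in A}\bigl(\Ent(s_k\mid\cF_t)-\iota_k\bigr)-\Delta.
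\]
By Han's inequality, the average of $\Ent(s_I\mid\cA)$ over $I$ is at least
$(d/m)\Ent(s_A\mid\cA)$. The mean relative entropy in the statement equals
$\sum_{k\in I}\Ent(s_k\mid\cF_t)-\Ent(s_I\mid\cA)$. Its average is thus at most
$(d/m)(\Delta+\sum_k\iota_k)$.
\end{proof}

\begin{lemma}\label{lem:harm}
For the pair $(\PP^s,\PP^\varphi)$, the difference
$|\Pi(\cR_t)-\Pi(\cF_t\vee\sigma(U))|$ is negligible at good times.
\end{lemma}
\begin{proof}
Consider the model with pool $A$ and $M+1$ slots, keeping the same function
$U(\omega)$. By the chain rule, there is an index $a$, depending on $t$, $H$
and the probes, such that
\[
 \Inf(U;\xi_a\mid\cA)\le\Delta/M\le\eta,\qquad
 \cA=\cF_t\vee\sigma(\xi_1,\dots,\xi_{a-1}).
\]
Let $\nu$ be the conditional law of $U$ given $\cA$ in this model. If $\xi_a$
is empty, the model is $\PP$. If $\xi_a=(\varphi,I)$, it is $\PP$ with one more
slot $(\varphi,I)$. By Pinsker's inequality, under each of these two laws the
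conditional law of $U$ given $\cA$ is negligibly far from $\nu$. Lemma
\ref{lem:post} shows that $\Inf(s_I;U\mid\cA)$ is negligible under $\PP$. So
the same statement holds under $\PP(\,\cdot\mid s_I=s)$.

By \eqref{eq:avoid} and \eqref{eq:suff}, it follows that
$|\Pi(\cA\vee\sigma(U))-\Pi(\cA)|$ is negligible for $(\PP^s,\PP^\varphi)$.
Since $\cF_t\subset\cA\subset\cR_t$, Proposition \ref{prop:switch} shows that
$\Pi(\cA)$ and $\Pi(\cR_t)$ are both negligibly far from $\Pi(\cF_t)$. Hence so
is $\Pi(\cA\vee\sigma(U))$, and so is its conditional expectation
$\Pi(\cF_t\vee\sigma(U))$.
\end{proof}

On $\cR_{t_0}$, the likelihood ratio between any two of the laws $\PP^s$ and
$\PP^\varphi$ lies between $e^{-2t_0B}$ and $e^{2t_0B}$, and $t_0B\le2w^{-3}$.
By Lemma \ref{lem:harm}, their ratios on $\cH_0$ lie in $[1/4,4]$ outside one
event that is negligible under all of them. Together with \eqref{eq:avoid},
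this gives the following fact.
\begin{equation}\label{eq:contig}
\begin{minipage}{0.85\textwidth}
An $\cH_0$-measurable variable bounded by $w^C$ that is negligible under one of
$\PP$, $\PP^s$, $\PP^\varphi$ is negligible under all of them.
\end{minipage}
\end{equation}

\section{Proof of the structural theorem}\label{sec:complete}

\subsection{Factorization}

Let $P_j$ be the channel
$s\mapsto\PP^s((y_{j+1},\dots,y_r)\in\cdot\mid\cH_j)$ with input set $S$, and
let $T_j=\bigotimes_{k\in I}\tau_j(k)$.

\begin{proposition}\label{prop:fact}
The variable $\sup_x|V(x,P_0)-V(x,T_0)|$ is negligible under $\PP$.
\end{proposition}
\begin{proof}
We construct $\cH_j$-measurable errors $e_j(s)$ such that
$|G_{P_j}(p)-G_{T_j}(p)|\le\sum_se_j(s)p_s$ for all $p$. We start with $e_r=0$.

Fix an atom of $\cH_{j-1}$. All probabilities in this paragraph are conditional
on it. Write $y=y_j$, $z_k=z_j(k)$ and $z=(z_k)_{k\in I}$. Let $q_k^\sigma$ be
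the law of $z_k$ under $\PP$ given $s_k=\sigma$, and put
$q^s=\bigotimes_kq_k^{s_k}$. Choose a representative of each class, and let
$T(z)$ be the product of the representatives named by $z$. Define
\[
 G'(p)=\sum_z\widetilde G_{T(z)}\bigl((p_sq^s(z))_s\bigr).
\]
By Proposition \ref{prop:cover}, used once for each site, and Lemma
\ref{lem:norm}, replacing $\widetilde G_{T_j}$ by $\widetilde G_{T(z)}$ costs
at most $d\eta\|p\|_1$. Let $\kappa(y\mid z)$ and $\kappa_k(y\mid z_k)$ be the
conditional laws of $y$ under $\PP$, chosen arbitrarily at null values. Put
\[
 a(s)=\|\PP^s(z,y)-q^s(z)\kappa(y\mid z)\|_1,\qquad
 a_k(\sigma)=\|\PP(z_k,y\mid s_k=\sigma)-q_k^\sigma(z_k)\kappa_k(y\mid z_k)\|_1.
\]
By homogeneity, multiplying $q^s(z)$ by a kernel that does not depend on $s$,
and summing over its output, leaves $G'$ unchanged. The Lipschitz property in
Lemma \ref{lem:norm} therefore gives
\begin{align*}
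 |G_{P_{j-1}}(p)-G'(p)|&\le\sum_sp_s\bigl(\E^s[e_j(s)\mid\cH_{j-1}]+d\eta+a(s)\bigr),\\
 |G_{T_{j-1}}(p)-G'(p)|&\le\sum_sp_s\Bigl(d\eta+\sum_{k\in I}a_k(s_k)\Bigr).
\end{align*}
Let $e_{j-1}(s)$ be the sum of the two brackets.

We check that $a(s)$ and $a_k(s_k)$ are negligible under $\PP^s$. By
\eqref{eq:avoid}, we may replace $\PP^s$ by $\PP(\,\cdot\mid s_I=s)$ throughout,
and average over $s=s_I$ under $\PP$. The mean of $a_k(s_k)$ is the mean
$\ell^1$ distance between $\PP(s_k\mid y)$ and $\PP(s_k\mid z_k)$. It is at most
$2\eta$, because $z_k$ records the first of these to precision $\eta$. The mean
of $a(s_I)$ is the mean $\ell^1$ distance between the two ends of the chain
\begin{align*}
 \PP(s_I)\,q^{s_I}(z)\,\kappa(y\mid z)
 &\approx\kappa(y\mid z)\prod_k\PP(z_k)\PP(s_k\mid z_k)
 \approx\PP(z,y)\prod_k\PP(s_k\mid z_k)\\
 &\approx\PP(z,y)\prod_k\PP(s_k\mid y)\approx\PP(s_I,z,y).
\end{align*}
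The first and last errors are negligible by Lemma \ref{lem:post} at $t_{j-1}$
and $t_j$. The second is negligible by \eqref{eq:pin}, and the third by the
bound on $a_k$.

Summing over $j$, we find that $e_0(s)$ is negligible under $\PP^s$. The
variable in the statement is at most $\zeta_1^{-1}\min(d,\sum_se_0(s))$, by
Lemma \ref{lem:norm}. Now use \eqref{eq:contig}.
\end{proof}

\subsection{Comparison with the original system}

Let $\widehat x_k$ be the estimate $\widehat D_{t_0}$ for the flip at $k\in A$.
Let $s^\circ=(-1,\dots,-1)$, and put
\[
 \widehat x(s)=\sum_{k\in I}\widehat x_k\mathbf 1\{s_k=1\},\qquad
 x(s)=X^s_{t_0}-X^{s^\circ}_{t_0},\qquad
 Y^\varphi=X^\varphi_{t_0}-X^{s^\circ}_{t_0}.
\]
Pass from $s^\circ$ to $s$ one site at a time. By Proposition
\ref{prop:switch} and \eqref{eq:avoid}, $|x(s)-\widehat x(s)|$ is negligible.
Also, $|Y^\varphi-\widehat Y^\varphi|$ is negligible, where
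$\widehat Y^\varphi$ is the estimate $\widehat D_{t_0}$ for the switch
$(s^\circ,\varphi)$. These statements hold under all the laws $\PP^{s'}$ and
$\PP^\varphi$, which are comparable on $\cR_{t_0}$.

Let $P$ be the channel $s\mapsto\PP^s(\,\cdot\mid\cH_0)$ in which each bit after
$t_0$ is a separate output, with its time as its exponent.

\begin{proposition}\label{prop:comp}
The variable $|V(\widehat x+\varphi,P)-\widehat Y^\varphi|$ is negligible under
$\PP$.
\end{proposition}
\begin{proof}
Fix $s$ and consider the switch $(s,\varphi)$. Let $R_t=e^{\Lambda_t}$, and let
$R_*$ be as in \eqref{eq:LRend}. Let $\widehat R_t$ and $\widehat R_*$ be the
same densities on $\cF_t\vee\sigma(U)$ and on $\cF_1$, respectively. They are
conditional expectations of $R_1$ and $R_*$, so all the logarithms are bounded
by $2B$. By \eqref{eq:LR}, $t^{-2}\Lambda_t$ is the derivative of $\Xi_t/t$.
Together with \eqref{eq:LRend}, this gives the identity
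\begin{equation}\label{eq:ident}
 Y^\varphi=x(s)+\varphi(s)-\int_{t_0}^1\log\frac{R_t}{R_{t_0}}\,\frac{dt}{t^2}
 -\log\frac{R_*}{R_{t_0}}.
\end{equation}
For $\eps\ge0$, define its counterpart
\[
 \mathcal B_\eps(s,\omega)=\widehat x(s)+\varphi(s)
 -\int_{t_0}^1\log\Bigl(\frac{\widehat R_t}{\widehat R_{t_0}}+\eps\Bigr)\frac{dt}{t^2}
 -\log\Bigl(\frac{\widehat R_*}{\widehat R_{t_0}}+\eps\Bigr).
\]

The sum over $j$ in \eqref{eq:var} is an integral against $dt/t^2$ on
$(t_0,1)$, and the weights of all the logarithms add up to $1/t_0$. Let $\mu$
be the law of $(\sigma_I,\omega)$ under $\PP^\varphi(\,\cdot\mid\cH_0)$. Taking
$Q=\mu$ in \eqref{eq:var} gives
\begin{equation}\label{eq:low}
 V(\widehat x+\varphi,P)\ge\E^\varphi[\mathcal B_0(\sigma_I,\omega)\mid\cH_0].
\end{equation}
For the other direction, take $Q=Q^*$. Let $\mu'(s,y)=\mu(s,y)+\eps P^s(y)$, a
measure of mass $1+2^d\eps$. By nonnegativity of relative entropy, replacing
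$Q^*$ by $\mu'$ inside the logarithms decreases the expectation in
\eqref{eq:var} by at most $2^d\eps/t_0$. After this replacement the bracket is
at most $\mathcal B_\eps$. Since $Q^*(s,y)\le P^s(y)$,
\begin{equation}\label{eq:up}
 V(\widehat x+\varphi,P)-\widehat Y^\varphi\le\frac{2^d\eps}{t_0}+
 \sum_s\E^s\bigl[(\mathcal B_\eps(s,\omega)-\widehat Y^\varphi)^+\bigm|\cH_0\bigr].
\end{equation}

The posteriors $R/(1+R)$ and $\widehat R/(1+\widehat R)$ are negligibly far
apart. This holds at good times by Lemma \ref{lem:harm}, and at $*$ by
Proposition \ref{prop:switch}. On $\{\eps/2\le R\le1/\eps\}$, the quantity
$\min(1,|\log R-\log\widehat R|)$ is at most $C/\eps$ times their distance.
Also $\PP^s(R>1/\eps)\le\eps$. Taking $\eps=\eta^c$ with $c$ small enough, we
conclude that
\begin{equation}\label{eq:logs}
 |\log R-\log\widehat R|\,\mathbf 1\{R\ge\eps/2\}
 \quad\text{is negligible under }\PP^s,
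\end{equation}
at good times and at $*$. At $t_0$ the indicator equals one, as
$R_{t_0}\in[1/2,2]$.

The restriction of $\PP^\varphi$ to $\{\sigma_I=s\}$ is at most $\PP^s$, by
\eqref{eq:LRend}, and it gives mass at most $\eps$ to $\{R<\eps/2\}$. So
\eqref{eq:ident} and \eqref{eq:logs} show that
$|\mathcal B_0(\sigma_I,\omega)-Y^\varphi|$ is negligible under $\PP^\varphi$.
On $\{R<\eps/2\}$ we have
$\log(R/R_{t_0})\le\log(\widehat R/\widehat R_{t_0}+\eps)$. So they also show
that $(\mathcal B_\eps-Y^\varphi)^+$ is negligible under $\PP^s$. In both
statements we may replace $Y^\varphi$ by $\widehat Y^\varphi$. The proposition
follows from \eqref{eq:low}, \eqref{eq:up} and \eqref{eq:contig}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:struct}]
Sample $H$, the probes, and $\omega$ from $\PP$. Let $\tr$ be the trial defined
by the pair $(\widehat x_k\mathbf 1\{\sigma=1\},\tau_0(k))$, with $k$ uniform in
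$A$. Independent uniform sites are distinct except with probability
$d^2/m\le\eta$. By \eqref{eq:totrial} and Proposition \ref{prop:fact},
$\E\cV_\tr(\varphi)$ is negligibly far from
\[
 \E\bigl[V(\widehat x+\varphi,P_0)-V(\widehat x,P_0)\bigr].
\]
The channel $P_0$ is obtained from $P$ by rounding each exponent up to the next
point of $\{t_1,\dots,t_r,1\}$. By Lemma \ref{lem:var}(b), this changes $V$ by
at most $Cd\,w^{-12}/t_0^2\le C/w$. Apply Proposition \ref{prop:comp} to
$\varphi$ and to the zero function, and use \eqref{eq:avoid}. Up to $C/w$ and a
negligible error, $\E\cV_\tr(\varphi)$ equals the mean of
$X^\varphi_{t_0}-X^0_{t_0}$ under $2^{-d}\sum_s\PP^s$.

By \eqref{eq:LR} and Jensen's inequality, $X^\varphi_t-X^0_t$ is a
submartingale under the law of the first system and a supermartingale under
that of the second. On $\cR_{t_0}$, all these laws agree up to factors
$e^{\pm2t_0B}$. So the last mean is within $Ct_0B^2\le C/w$ of
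$\E(X_0^\varphi-X_0^0)$. The pool $A\setminus I$ has $m-d$ sites, and the law of
$H$ is permutation invariant, so this is the quantity in the theorem. Finally,
choose $C_1$ so that every negligible error is at most $C/w$.
\end{proof}

\section{Proof of the M\'ezard--Parisi lower bound}\label{sec:final}

Constants $C$ may now depend on $K$ and $\lambda$. Let $\eps=N^{-c_0}$, where
$c_0>0$ is a small absolute constant. Since $|F_N|$ and $|\cP(\tr)|$ are at most
$C(1+\|J\|)$, we may assume that $N$ is large.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{1. Bounded interactions.}
Suppose first that $J\le1/\eps$. We show that
\begin{equation}\label{eq:bounded}
 F_N\ge\cP_*-C\eps.
\end{equation}
Let $w=\lceil\eps^{-3}\rceil$ and $d=\lceil2\log(1/\eps)\rceil$. Replace
$\varphi_{\rm cav}$ by zero when $(K-1)N_1>d$. By the Poisson tail bound, this
changes any of its mean values below by at most $Ce^{-d}/\eps\le C\eps$. Regard
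$\theta$ and the truncated $\varphi_{\rm cav}$ as functions of $d$ spins. Let
$\varpi$ be the uniform mixture of their laws and the point mass at zero.

Let $\Psi(n,\mu)=\E X_0$ for the model with $n$ sites and a
$\mathrm{Pois}(\mu)$ number of clauses, perturbed as in Theorem
\ref{thm:struct} on its first $n_1=m-d+Ld$ sites. Put $n_0=\lceil\eps^2N\rceil$,
and take $c_0$ so small that $n_0\ge w^{C_0+5}$. Pinning a site costs at most
$C/\eps$ on average, and each slot or threshold costs at most $w^2$. Hence
\begin{equation}\label{eq:cost}
 |\Psi(n,\lambda n)-nF_n|\le Cw^{C_0+3}\qquad(n\ge n_0).
\end{equation}

Fix $n_0\le n<N$, and put $\mu_n=\lambda n^K/(n+1)^{K-1}$. In the model with
$n+1$ sites, the clauses avoiding the last site have mean number $\mu_n$. Those
containing it once have mean number $\lambda K+O(1/n)$, and the rest have mean
number $O(1/n)$. Summing over the last spin adds $\varphi_{\rm cav}$, evaluated
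at independent uniform sites. These sites are distinct and avoid the first
$n_1$ sites, except with probability $Cdn_1/n$. Therefore
\[
 \Psi(n+1,\lambda(n+1))-\Psi(n,\mu_n)
 =\E(X_0^{\varphi_{\rm cav}}-X_0^0)+O(\eps),
\]
where the right side refers to the system with parameters $(n,\mu_n)$.

Next, $\lambda n-\mu_n=\lambda(K-1)+O(1/n)$, and $\partial_\mu\Psi(n,\mu)$ is
the mean effect of one more clause. For $\mu\in[\mu_n,\lambda n]$, the laws
$\mathrm{Pois}(\mu)$ and $\mathrm{Pois}(\mu_n)$ are within $C/\sqrt n$ in total
variation. Therefore, in the same system,
\[
 \Psi(n,\lambda n)-\Psi(n,\mu_n)=\lambda(K-1)\E(X_0^\theta-X_0^0)+O(\eps).
\]

Except with probability $CNe^{-1/\eps}$, every site lies in at most $1/\eps$
clauses. This event is permutation invariant, and on it a spin flip changes the
Hamiltonian by at most $w$. Condition on it and apply Theorem
\ref{thm:struct}. Subtracting the last two displays gives
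\[
 \Psi(n+1,\lambda(n+1))-\Psi(n,\lambda n)\ge\E\cP(\tr)-C\eps\ge\cP_*-C\eps.
\]
Sum over $n$ and use \eqref{eq:cost}. The first $n_0$ sites contribute
$O(n_0/\eps)=O(\eps N)$, and \eqref{eq:bounded} follows.

\emph{2. Scaling.}
For $a>0$, write $F_N(a)$ and $\cP_*(a)$ for the model $(a\theta,ah)$. If
$a<1$, then
\begin{equation}\label{eq:scale}
 F_N(1)\ge\frac{F_N(a)-\log2}a,\qquad \cP_*(1)\le\frac{\cP_*(a)}a.
\end{equation}
The first inequality follows by comparing both sides with $E_N$. For the
second, take a trial $\tr$. Let $\tr'$ have exponents
$a\zeta_1,\dots,a\zeta_r,a$ and the additional coordinate $Z_{r+1}=\sigma$. Then
$\cV_{\tr'}(\varphi)=\cV_\tr(a\varphi)/a$ for every $\varphi$. It remains to note
that $a\log\sum_\varsigma e^{y_\varsigma}\le\log\sum_\varsigma e^{ay_\varsigma}$
in \eqref{eq:star}.

\emph{3. General interactions.}
Let $a=\min\{1,\eps^{-1/3}/(1+\|J\|)\}$. In the model $(a\theta,ah)$, replace by
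zero each clause or field whose supremum norm exceeds $1/(2\eps)$. This changes
$F_N(a)$ and every trial value by at most
$C\eps a^2\|J\|^2\le C\eps^{1/3}$. By \eqref{eq:bounded},
$F_N(a)\ge\cP_*(a)-C\eps^{1/3}$. If $a=1$, this is \eqref{eq:main} with
$c=c_0/3$. If $a<1$, then \eqref{eq:scale} gives
\[
 F_N\ge\cP_*-C/a=\cP_*-C(1+\|J\|)\eps^{1/3}.
\]
This proves \eqref{eq:main}. The Franz--Leone bound then gives \eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zero}]
A trial for $(\beta\theta,\beta h)$ gives a ground-state trial with exponents
$\beta\zeta_1,\dots,\beta\zeta_r,\beta$, as in step 2. Hence
$\cP_\infty\le\cP_*(\beta)/\beta$. Conversely, dividing the exponents of a
ground-state trial by a large $\beta$ gives a trial for
$(\beta\theta,\beta h)$. Its value divided by $\beta$ exceeds the original value
by at most $(\log2)/\beta$. So $\cP_*(\beta)/\beta\to\cP_\infty$ as
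$\beta\to\infty$. Also $F_N(\beta)/\beta\to E_N$. Apply Theorem \ref{thm:main}
to $(\beta\theta,\beta h)$, divide by $\beta$, and let $\beta\to\infty$ with $N$
fixed.
\end{proof}

\end{document}
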